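# Inhomogeneous Strichartz estimates with equal time exponents, and beyond the Foschi–Vilela range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bez, Cunanan and Lee proved weak-type inhomogeneous Strichartz estimates on the critical line when $q>\tilde q'$. We settle the remaining case $q=\tilde q'$ in their abstract setting. The estimate holds at every such point of their range, including $q=1$, with one exception, where it is false. We also remove the restrictions $q\le r$, $\tilde q\le\tilde r$ from Foschi's strong-type theorem, and we show that the Foschi–Vilela condition on the spatial exponents cannot be relaxed under the abstract hypotheses. For the free Schrödinger equation in every dimension $d\ge3$, we nevertheless prove strong-type estimates on an open set of exponents violating that condition.

## 1. Introduction

### 1.1. Setting

Let $\mathcal H$ be a Hilbert space, $(\mathcal B_0,\mathcal B_1)$ a Banach couple, and $\mathcal B_\theta=(\mathcal B_0,\mathcal B_1)_{\theta,2}$ for $0<\theta<1$. Suppose that $U(t):\mathcal H\to\mathcal B_0^*$ satisfies
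$$\|U(t)f\|_{\mathcal B_0^*}\lesssim\|f\|_{\mathcal H},\qquad \|U(t)U^*(s)g\|_{\mathcal B_1^*}\lesssim|t-s|^{-\sigma}\|g\|_{\mathcal B_1}.\tag{H}$$
Put $TF(t)=\int_{s<t}U(t)U^*(s)F(s)\,ds$. We study the estimates
$$\|TF\|_{L^q_t\mathcal B_\theta^*}\lesssim\|F\|_{L^{\tilde q'}_t\mathcal B_{\tilde\theta}},\tag{S}$$
$$\|TF\|_{L^{q,\infty}_t\mathcal B_\theta^*}\lesssim\|F\|_{L^{\tilde q'}_t\mathcal B_{\tilde\theta}},\tag{W}$$
under the scaling condition
$$\frac1q+\frac1{\tilde q}=\frac\sigma2(\theta+\tilde\theta).\tag{1.1}$$
We assume $\sigma>1$ throughout. For $\sigma\le1$, the case $q=\tilde q'$ occurs only at the forbidden endpoint $\sigma=\theta=\tilde\theta=1$.

For $(\mathcal B_0,\mathcal B_1)=(L^2,L^1)$, put $r=2/(1-\theta)$ and $\tilde r=2/(1-\tilde\theta)$. Then $\mathcal B_\theta^*=L^{r,2}\subset L^r$ and $L^{\tilde r'}\subset\mathcal B_{\tilde\theta}$, so (S) and (W) imply their Lebesgue space versions. The Schrödinger group $e^{it\Delta}$ on $\mathbb R^d$ has $\sigma=d/2$.

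### 1.2. Known results

The *Foschi–Vilela condition* is
$$(\sigma-1)(1-\theta)\le\sigma(1-\tilde\theta),\qquad(\sigma-1)(1-\tilde\theta)\le\sigma(1-\theta).\tag{1.2}$$
Assume (1.1) and (1.2). Call the exponents *acceptable* if $0<1/q<\sigma\theta$ and $0<1/\tilde q<\sigma\tilde\theta$.

* Extending Keel–Tao [KT], Foschi [Fo], Vilela [V] and Taggart [T] proved (S) for acceptable exponents with $q>\tilde q'$. The version for general Banach couples is Taggart's.
* For $q=\tilde q'$, Foschi requires strict inequalities in (1.2), and also $q\le r$, $\tilde q\le\tilde r$. He describes the latter as a seemingly technical condition that he could not avoid. Taggart's version uses interpolation spaces whose second indices are $q,q'$ instead of $2$.
* On the *critical line* $1/q=\sigma\theta$, Bez, Cunanan and Lee [BCL, Theorem 1.1] proved (W) for $q>\tilde q'$, extending Lee–Seo [LS1]. They left $q=\tilde q'$ open, and singled out the estimate $L^1_tL^{r'}_x\to L^{1,\infty}_tL^r_x$ [BCL, §3.2].
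* For the Schrödinger equation, Koh [K] and Koh–Seo [KS] treat further exponents, including the corners of the region (1.2). To my knowledge, no estimate $L^{\tilde q'}_tL^{\tilde r'}_x\to L^q_tL^r_x$ for general $F$ was known outside (1.2); see the introductions of [KS, LS2]. The estimates of [LS2] outside that region concern the reversed norms $L^r_xL^q_t$.

### 1.3. New results

Put $q_*=2-1/\sigma$. When $q=\tilde q'$, condition (1.1) reads $\theta+\tilde\theta=2/\sigma$, and (1.2) becomes $\theta,\tilde\theta\ge1/(2\sigma-1)$. On the critical line this means $1\le q\le q_*$.

**Theorem 1.** *Assume (H), and let $\theta+\tilde\theta=2/\sigma$ with $\theta,\tilde\theta>1/(2\sigma-1)$.*

*(a) If $1/q=\sigma\theta\le1$, so that $1\le q<q_*$, then (W) holds with $\tilde q'=q$.*

*(b) If $1<q<\infty$, $1/q<\sigma\theta$ and $1/q'<\sigma\tilde\theta$, then (S) holds with $\tilde q'=q$.*

**Theorem 2.** *For every $\sigma>1$ there is a family $U(t)$ satisfying (H), with $(\mathcal B_0,\mathcal B_1)=(L^2(X),L^1(X))$, that has the following property. For exponents satisfying (1.1), estimate (W) fails if the first inequality in (1.2) fails. It also fails if that inequality is an equality and $q=\tilde q'$.*

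Thus [BCL, Theorem 1.1] remains true with $1/q\le1/\tilde q'$ in place of $1/q<1/\tilde q'$, except at $q=\tilde q'=q_*$, where it is false. By duality and time reversal, Theorem 2 also applies to (S) and the second inequality in (1.2). Hence, among acceptable exponents with (1.1) and $q\ge\tilde q'$, Theorem 1(b) and [T] give *all* the estimates (S) that follow from (H).

For the Schrödinger equation, write
$$\delta=\frac12-\frac1r,\qquad\kappa=\frac{d-2}r-\frac d{\tilde r}.$$
The first inequality in (1.2) is $\kappa\le0$. The scaling condition is
$$\frac1q+\frac1{\tilde q}=\frac d2\Big(1-\frac1r-\frac1{\tilde r}\Big)=\frac12+(d-1)\delta+\frac\kappa2.\tag{1.3}$$

**Corollary 3.** *Let $U(t)=e^{it\Delta}$, $d\ge3$, $1\le q<\infty$, $1/q=d\delta$, $1\le\tilde q\le\infty$ and $2\le\tilde r\le\infty$. Exclude the case $q=\tilde q'=2-2/d$. Then $T:L^{\tilde q'}_tL^{\tilde r'}_x\to L^{q,\infty}_tL^r_x$ is bounded if and only if (1.3) holds, $q\ge\tilde q'$ and $\kappa\le0$. In particular,*
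$$\|TF\|_{L^{1,\infty}_tL^{2d/(d-2)}_x}\lesssim\|F\|_{L^1_tL^{2d/(d+2)}_x}.$$

Theorem 1(a) also applies to the Besov couple used in [BCL, §2.2]. It extends their wave equation estimates to $1\le q=\tilde q'<2-2/(d-1)$ for $d\ge4$.

By Theorem 2, the next result cannot be deduced from (H).

**Theorem 4.** *Let $U(t)=e^{it\Delta}$, $d\ge3$ and $2<r,\tilde r<\infty$. Assume (1.3), $1/q+1/\tilde q\le1$, and*
$$0<\kappa<\min\Big\{\frac\delta2,\frac1{dr}\Big\}.\tag{1.4}$$
*Then $\|TF\|_{L^q_tL^r_x}\lesssim\|F\|_{L^{\tilde q'}_tL^{\tilde r'}_x}$ whenever*
$$d\kappa<\frac1q<d\delta-\frac\kappa2.\tag{1.5}$$

For every $2<r<2(d-1)/(d-2)$, all small $\kappa>0$ are allowed. The upper bound in (1.5) is sharp up to the endpoint, by an example of Lee and Seo (Lemma 7). For instance, in $\mathbb R^3$,
$$\|TF\|_{L^q_tL^{15/4}_x}\lesssim\|F\|_{L^q_tL^{15/14}_x}$$
holds for $3/2<q<5$ and fails for $q<3/2$.

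For the Schrödinger equation itself, the case excluded in Corollary 3 remains open. I also do not claim that (1.4) or the lower bound in (1.5) is optimal.

**Methods.** The atomic and Whitney decompositions follow [KT, Fo]. A related interplay of energy and dispersive bounds appears in Hadama's proof of the Keel–Tao endpoint [H]. In Theorem 1(a) we estimate the bad part of a Calderón–Zygmund decomposition in $L^2$, an idea of Fefferman [Fe] and Christ [C]. The key input is a Bessel inequality for atoms of varying scales. Theorem 4 combines refined decoupling [GIOW] with a bound for the number of large wave packets that a forcing term can produce.

**Conventions.** We assume that $t\mapsto U^*(t)f$ is strongly measurable. Estimates are proved for simple, boundedly supported $F$ with values in $\mathcal D=\mathcal B_0\cap\mathcal B_1$. If $\mathcal B_\theta$ is not separable, $\|TF(t)\|_{\mathcal B_\theta^*}$ means the essential supremum of the functions $|\langle TF(t),g\rangle|$ over $g\in\mathcal D$ with $\|g\|_{\mathcal B_\theta}\le1$.

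We write $M$ for the uncentred maximal operator on $\mathbb R$, and $M_uf=(M|f|^u)^{1/u}$. By Fefferman–Stein [FS], $M_u$ is bounded on $L^q(\ell^2)$ if $u<\min(q,2)$ and $q<\infty$. The operator $E_k$ averages over dyadic intervals of length $2^k$.

## 2. A positive operator, and the proof of Theorem 1(b)

Put $a=\sigma\theta/2$ and $\tilde a=\sigma\tilde\theta/2$. The hypotheses of Theorem 1 say that
$$a+\tilde a=1,\qquad a,\tilde a>\frac1{2q_*}.$$

Call $f\in\mathcal D$ a *$k$-atom* if $\|f\|_{\mathcal B_0}\le1$ and $\|f\|_{\mathcal B_1}\le2^{k\sigma/2}$. By the discrete $J$-method [BL, §§3.2–3.3], each $g\in\mathcal D$ can be written as $\sum_l2^{-la}\beta_lg_l$, where $g_l$ is an $l$-atom, $\beta_l\ge0$ and $\|\beta\|_{\ell^2}\lesssim\|g\|_{\mathcal B_\theta}$. The sum can be taken finite: in the proof of the fundamental lemma, use the splittings $g+0$ and $0+g$ for large $|l|$.

By monotone convergence, it suffices to estimate $\langle TF(t),G(t)\rangle$ for simple $\mathcal D$-valued $G$ with $\|G(t)\|_{\mathcal B_\theta}\le1$. Decompose
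$$F(s)=\sum_k2^{-k\tilde a}\alpha_k(s)f_k(s),\qquad G(t)=\sum_l2^{-la}\beta_l(t)g_l(t).$$
Define
$$K_{kl}(s,t)=|\langle U^*(s)f_k(s),U^*(t)g_l(t)\rangle|,\qquad P_{kl}h(t)=2^{-k\tilde a-la}\int K_{kl}(s,t)h(s)\,ds,$$
and $(P\alpha)_l=\sum_kP_{kl}\alpha_k$. Then
$$|\langle TF(t),G(t)\rangle|\lesssim\|P\alpha(t)\|_{\ell^2},\qquad\|\alpha(s)\|_{\ell^2}\lesssim\|F(s)\|_{\mathcal B_{\tilde\theta}}.$$
It therefore suffices to prove strong or weak bounds for $P$ on $L^q(\ell^2)$, uniformly in the atoms.

In §§2–3 we always write $j=(k+l)/2$. By (H),
$$K_{kl}(s,t)\lesssim\min\{1,2^j/|t-s|\}^\sigma.\tag{2.1}$$

**Lemma 5.** *Let $\mathcal I$ be a family of disjoint dyadic intervals, with $|I|=2^{k(I)}$, such that*
$$|I|\le100\,(|I'|+\operatorname{dist}(I,I'))\qquad(I,I'\in\mathcal I).\tag{2.2}$$
*Fix $l$ and $t$, and put $K_I=\sup_{s\in I}K_{k(I),l}(s,t)$. Then $\sum_IK_I^2\lesssim1$. Consequently, for $1\le u<2$ and $x_I\ge0$,*
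$$\sum_IK_Ix_I\lesssim\Big(\sum_IK_I^{2-u}x_I^u\Big)^{1/u}.\tag{2.3}$$

*Proof.* Choose any $s_I\in I$, and put $v_I=U^*(s_I)f_{k(I)}(s_I)$. With $D=|I|+|I'|+\operatorname{dist}(I,I')$, we claim that
$$|\langle v_I,v_{I'}\rangle|\lesssim(|I||I'|)^{\sigma/2}D^{-\sigma}.$$
If $\operatorname{dist}(I,I')\ge\min(|I|,|I'|)$, then (2.2) gives $D\sim\operatorname{dist}(I,I')$, and we use the dispersive estimate. Otherwise (2.2) gives $|I|\sim|I'|\sim D$, and we use the energy estimate.

Since $\sigma>1$, $|I'|\le D$, and the intervals are disjoint,
$$\sum_{I'}|\langle v_I,v_{I'}\rangle||I'|^{1/2}\lesssim|I|^{\sigma/2}\sum_{I'}\frac{|I'|}{D^{(\sigma+1)/2}}\lesssim|I|^{\sigma/2}\int\frac{ds}{(|I|+|s-s_I|)^{(\sigma+1)/2}}\lesssim|I|^{1/2}.$$
By Schur's test, the Gram matrix is bounded on $\ell^2$. Hence $\sum_I|\langle v_I,v\rangle|^2\lesssim\|v\|^2$ for all $v\in\mathcal H$. Take $v=U^*(t)g_l(t)$, and then the supremum over the points $s_I$. Finally, (2.3) is Hölder's inequality applied to $K_I=K_I^{2/u'}K_I^{(2-u)/u}$. ∎

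For $1\le u<q_*$, put
$$\gamma=\sigma(2-u)>1,\qquad\Phi_j(t)=2^{-j}(1+2^{-j}|t|)^{-\gamma}.$$

**Lemma 6.** *For $h\ge0$ and $1\le u<q_*$,*
$$P_{kl}h\lesssim2^{-(l-k)(a-\frac1{2u})}\big(\Phi_j*(E_kh)^u\big)^{1/u}\qquad(k\le l),$$
$$P_{kl}^*h\lesssim2^{-(k-l)(\tilde a-\frac1{2u})}\big(\Phi_j*(E_lh)^u\big)^{1/u}\qquad(k\ge l).$$

*Proof.* Let $k\le l$. Apply (2.3) to all dyadic intervals of length $2^k$, with $x_I=\int_Ih$. Since $k\le j$, (2.1) gives $K_I^{2-u}\lesssim2^{j-k}\int_I\Phi_j(t-s)\,ds$. Thus
$$\int K_{kl}(s,t)h(s)\,ds\lesssim2^{k+(j-k)/u}\big(\Phi_j*(E_kh)^u\big)^{1/u}(t).$$
Multiplying by $2^{-k\tilde a-la}$ gives the first bound. The second follows by exchanging the roles of $F$ and $G$. ∎

*Proof of Theorem 1(b).* Choose $u$ with $\max(1,\frac1{2a})<u<\min(q,q_*)$. For $k\le l$, the function $\Phi_j$ varies by a bounded factor on intervals of length $2^k$. Jensen's inequality therefore gives $\Phi_j*(E_kh)^u\lesssim\Phi_j*h^u\lesssim M(h^u)$. Hence
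$$P_{kl}\alpha_k\lesssim2^{-\epsilon(l-k)}M_u\alpha_k$$
for some $\epsilon>0$. By Young's inequality on $\ell^2$ and [FS], the part of $P$ with $k\le l$ is bounded on $L^q(\ell^2)$.

The same argument, with $\max(1,\frac1{2\tilde a})<u<\min(q',q_*)$, bounds the adjoint of the remaining part on $L^{q'}(\ell^2)$. ∎

## 3. Proof of Theorem 1(a)

Now $1\le q<q_*$ and $a=\frac1{2q}\le\frac12\le\tilde a$, so
$$2^{-k\tilde a-la}=2^{-k/q'-j/q}.\tag{3.1}$$
Since $\sigma(2-q)>1$, we can fix $u\in(q,q_*)$ so close to $q$ that $\gamma/u>1/q$.

Put $\rho(s)=\|\alpha(s)\|_{\ell^2}^q$ and $\Omega=\{M\rho>1\}$. Then $|\Omega|\lesssim\int\rho$, and $\rho\le1$ almost everywhere off $\Omega$. By homogeneity and Chebyshev's inequality, it suffices to prove
$$\int_{\Omega^c}\|P\alpha\|_{\ell^2}^2\lesssim\int\rho.\tag{3.2}$$

Decompose $\Omega$ into dyadic Whitney intervals $Q$, with $|Q|=2^{i(Q)}$ and $|Q|\le\operatorname{dist}(Q,\Omega^c)\le4|Q|$. Then
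$$\int_Q\rho\le5|Q|,\qquad|Q|\le5|Q'|+\operatorname{dist}(Q,Q').\tag{3.3}$$
Let $y_{Q,k}=(|Q|^{-1}\int_Q\alpha_k^q)^{1/q}$. Since $q\le2$, Minkowski's inequality gives
$$\sum_ky_{Q,k}^2\le\Big(\frac1{|Q|}\int_Q\rho\Big)^{2/q}\lesssim1.\tag{3.4}$$

With $i=i(Q)$, divide the terms $P_{kl}(\alpha_k1_Q)$ into three classes:
$$\text{(0)}\ \ i\le\min(k,j);\qquad\text{(1)}\ \ k<i;\qquad\text{(2)}\ \ j<i\le k.$$
Put the terms $P_{kl}(\alpha_k1_{\Omega^c})$ in class (0).

**Class (0).** With $k_0=\lfloor\min(k,j)\rfloor$, there is $\epsilon>0$ such that
$$\|P_{kl}h\|_2\lesssim2^{-\epsilon|k-l|}\|E_{k_0}h\|_2\qquad(h\ge0).\tag{3.5}$$
For $k\le l$, this follows from Lemma 6 and Young's inequality in $L^{2/u}$, because $\frac1{2u}<a\le\tilde a$. For $k>l$, test against $g\ge0$, and let $\Psi=(\Phi_j*(E_lg)^u)^{1/u}$. This function varies by a bounded factor on intervals of length $2^{k_0}\le2^j$. Hence
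$$\int h\Psi\lesssim\int(E_{k_0}h)\Psi\lesssim\|E_{k_0}h\|_2\|g\|_2,$$
and Lemma 6 again gives (3.5).

Let $\bar\alpha_k$ equal $\alpha_k$ off $\Omega$, and equal the mean of $\alpha_k$ on each $Q$. By (3.4),
$$\|\bar\alpha\|_{L^2(\ell^2)}^2\lesssim\int_{\Omega^c}\rho^{2/q}+|\Omega|\lesssim\int\rho.$$
For fixed $k,l$, the class (0) input $h$ is the restriction of $\alpha_k$ to $\Omega^c\cup\bigcup_{i(Q)\le k_0}Q$. Thus $E_{k_0}h\le E_{k_0}\bar\alpha_k$. By (3.5) and Young's inequality on $\ell^2$, class (0) satisfies (3.2).

**An auxiliary bound.** For $n\in\frac12\mathbb Z$, put $m_{Q,n}(t)=\min\{1,2^n|Q|/\operatorname{dist}(t,Q)\}$. For $\lambda>1$, $1\le v<2$ and $y_Q\ge0$, we have
$$\Big\|\Big(\sum_Qy_Q^vm_{Q,n}^\lambda\Big)^{1/v}\Big\|_{L^2(\Omega^c)}\lesssim\min(2^n,2^{n\lambda})^{1/v}\Big(\sum_Q|Q|y_Q^2\Big)^{1/2}.\tag{3.6}$$
Indeed, if $g\ge0$ is supported in $\Omega^c$, then
$$\int g\,m_{Q,n}^\lambda\lesssim\min(2^n,2^{n\lambda})\,|Q|\inf_QMg.$$
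For $n\ge0$, this is the usual bound for an integrable decreasing kernel of width $2^n|Q|$. For $n<0$, use $m_{Q,n}=2^nm_{Q,0}$ on $\Omega^c$. Multiply by $y_Q^v$ and sum. Duality and the boundedness of $M$ on $L^{(2/v)'}$ give (3.6).

**Classes (1) and (2).** Group the terms according to $n=j-i(Q)$. Given $n$, $l$ and $Q$, the index $k$ is determined:
$$k=k_Q=2(i(Q)+n)-l.$$
Let $B^{(1)}_{n,l}$ and $B^{(2)}_{n,l}$ be the sums over $Q$ of the corresponding terms.

In class (1), split each participating $Q$ into dyadic intervals $I$ of length $2^{k_Q}=2^{2n-l}|Q|^2<|Q|$. The family of all these intervals satisfies (2.2). To see this, let $I\subset Q$ and $I'\subset Q'$. By (3.3), either $|Q|\le2\operatorname{dist}(Q,Q')$ or $|Q|\le10|Q'|$. In the first case $|I|\le2\operatorname{dist}(I,I')$, and in the second $|I|\le100|I'|$.

For $I\subset Q$ and $k=k_Q$, put
$$x_I=2^{-k/q'-j/q}\int_I\alpha_k\le2^{-j/q}\|\alpha_k\|_{L^q(I)}.$$
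Since $u\ge q$, we have $\sum_{I\subset Q}x_I^u\le(2^{-n/q}y_{Q,k_Q})^u$. Also $K_I\lesssim m_{Q,n}(t)^\sigma$ by (2.1). Applying (2.3) to the whole family and using (3.1), we obtain
$$B^{(1)}_{n,l}\lesssim2^{-n/q}\Big(\sum_Qy_{Q,k_Q}^u\,m_{Q,n}^\gamma\Big)^{1/u}.$$

Class (2) occurs only for $n<0$. There $2^{-k/q'}\le|Q|^{-1/q'}$, so (2.1), (3.1) and Hölder's inequality give
$$B^{(2)}_{n,l}\lesssim2^{-n/q}\sum_Qy_{Q,k_Q}\,m_{Q,n}^\sigma.$$

Apply (3.6) with $(v,\lambda)=(u,\gamma)$ and $(v,\lambda)=(1,\sigma)$. Since $1/u<1/q<\gamma/u$ and $1/q<\sigma$, there is $\epsilon>0$ such that
$$\|B^{(1)}_{n,l}+B^{(2)}_{n,l}\|_{L^2(\Omega^c)}^2\lesssim2^{-\epsilon|n|}\sum_Q|Q|\,y_{Q,k_Q}^2.$$
For fixed $n$ and $Q$, the map $l\mapsto k_Q$ is injective. By (3.4), the sum over $l$ is therefore $O(2^{-\epsilon|n|}|\Omega|)$. Summing over $n$ by the triangle inequality in $L^2(\Omega^c;\ell^2)$ proves (3.2). ∎

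## 4. Counterexamples

*Proof of Theorem 2.* Let $X=\{0,1,2,\dots\}$, where the point $j$ has mass $2^{j(2\sigma-1)}$. Let $\mathcal H=L^2(\mathbb R)$ and $D_j=[2^j,2^{j+1})$. Define
$$U(t)f(j)=2^{-j\sigma}\int_{t-D_j}f.$$
By Cauchy–Schwarz and the disjointness of the $D_j$, we have $\|U(t)f\|_{L^2(X)}\le\|f\|_2$. The kernel of $U(t)U^*(s)$ with respect to the measure on $X$ is
$$2^{-(i+j)\sigma}\,|(t-D_j)\cap(s-D_i)|.$$
It is at most $2^{-\sigma\max(i,j)}$, and it vanishes unless $|t-s|<2^{\max(i,j)+1}$. Thus (H) holds.

Take $F(s)=1_{[0,2R]}(s)1_{\{0\}}$ with $R$ large. For $R\le t\le2R$ and $2\le2^j\le R/2$,
$$TF(t)(j)=2^{-j\sigma}\int_0^t|D_j\cap(\tau+D_0)|\,d\tau=2^{j(1-\sigma)}.$$
Put $\mu=(2\sigma-1)/r-(\sigma-1)$. Then (W) implies
$$\Big(\sum_{2\le2^j\le R/2}2^{jr\mu}\Big)^{1/r}\lesssim R^{1/\tilde q'-1/q}.$$
By (1.1),
$$\frac1{\tilde q'}-\frac1q=\mu-\Big(\frac{\sigma-1}r-\frac\sigma{\tilde r}\Big).$$
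The last term of the sum therefore forces $(\sigma-1)/r\le\sigma/\tilde r$, which is the first inequality in (1.2). If equality holds and $q=\tilde q'$, then $\mu=0$, and we obtain the false bound $(\log R)^{1/r}\lesssim1$. ∎

From now on, $U(t)=e^{it\Delta}$ on $\mathbb R^d$, with $d\ge3$. The next example is due to Lee and Seo (see [LS1] and [LS2, §4]). We include a short verification that covers weak-type bounds.

**Lemma 7.** *Assume (1.3) and $r\ge2$. If $T:L^{\tilde q'}_tL^{\tilde r'}_x\to L^{q,\infty}_tL^r_x$ is bounded, then $1/q\le d\delta-\kappa/2$.*

*Proof.* Let $F(s,x)=\chi(s/R)e^{-is}\psi(x)$. Here $\chi\in C_c^\infty(0,1)$ has integral $1$, and $\hat\psi\in C_c^\infty(\mathbb R^d\setminus\{0\})$ equals $1$ near the unit sphere. For $R^2\le t\le2R^2$,
$$\widehat{TF}(t,\xi)=e^{-it|\xi|^2}g(\xi),\qquad g(\xi)=R\,\hat\chi(R(1-|\xi|^2))\,\hat\psi(\xi),\qquad\|g\|_2\sim R^{1/2}.$$
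The spatial Fourier transform of $(|x|^2-4t^2)TF$ is
$$e^{-it|\xi|^2}\big[4t^2(|\xi|^2-1)g+4it\,\xi\cdot\nabla g+2idt\,g-\Delta g\big].$$
Its $L^2$ norm is $O(R^3\|g\|_2)$. Hence half the $L^2$ mass of $TF(t)$ lies in the shell $\big||x|^2-4t^2\big|\le CR^3$, which has measure $O(R^{2d-1})$.

By Hölder's inequality, $\|TF(t)\|_r\gtrsim R^{1/2-(2d-1)\delta}$. Boundedness thus forces $2/q+1/2-(2d-1)\delta\le1/\tilde q'$. By (1.3), this is the claim. ∎

*Proof of Corollary 3.* On the critical line, (1.3) gives $1/\tilde q=\frac d2(1/r-1/\tilde r)$. Hence $\tilde r\ge r$, and (1.2) reduces to $\kappa\le0$. Sufficiency is [BCL, Corollary 1.2] when $q>\tilde q'$, and Theorem 1(a) when $q=\tilde q'$.

Conversely, scaling forces (1.3). Sums of $N$ widely separated time translates of a fixed test function force $N^{1/q}\lesssim N^{1/\tilde q'}$. Lemma 7 forces $\kappa\le0$. ∎

## 5. A local estimate for the Schrödinger equation

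Put $p=2(d+2)/d$ and $\Sigma=[2,4]\times\mathbb R^d$.

**Proposition 8.** *Let $0\le\lambda<\lambda_0:=\frac{d-1}{(d+1)(d-2)}$, and let $F\in L^2([0,1];L^1\cap L^2)$. Then*
$$\|TF\|_{L^p(\Sigma)}\lesssim\|F\|_{L^1_tL^1_x}^{\frac1{d+2}}\,N(F)^{\frac{d+1}{d+2}},\qquad N(F):=\|F\|_{L^2_tL^1_x}^\lambda\|F\|_{L^2_tL^{2d/(d+2)}_x}^{1-\lambda}.$$

We use the endpoint estimate of [KT] and its dual:
$$\|e^{it\Delta}f\|_{L^2_tL^{2d/(d-2)}_x}\lesssim\|f\|_2,\qquad\Big\|\int e^{-is\Delta}F(s)\,ds\Big\|_2\lesssim\|F\|_{L^2_tL^{2d/(d+2)}_x}.\tag{5.1}$$

### 5.1. Wave packets

Fix $\varphi$ with $\hat\varphi\in C_c^\infty((-1,1)^d)$ and $\sum_{v\in\mathbb Z^d}|\hat\varphi(\xi-v)|^2=1$. For $z=(n,v)\in\mathbb Z^d\times\mathbb Z^d$, put
$$\varphi_z(x)=e^{iv\cdot x}\varphi(x-n),\qquad\phi_z(t)=e^{it\Delta}\varphi_z,\qquad\omega_z(t,x)=(1+|x-n-2tv|)^{-d-1}.$$
The $\varphi_z$ form a Parseval frame for $L^2$. By Galilean invariance, $|\phi_z|\lesssim\omega_z$ for $0\le t\le4$.

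We need two elementary bounds. First, for $z\ne z'$,
$$\int_0^4\Big(\sup_x\omega_z\omega_{z'}+\int\omega_z\omega_{z'}\,dx\Big)dt\lesssim\int_0^4\frac{dt}{(1+|n-n'+2t(v-v')|)^{d+1}}\lesssim\frac1{|z-z'|}.\tag{5.2}$$
For the last step, integrate in $t$ if $|v-v'|\ge|z-z'|/20$. Otherwise $|n-n'+2t(v-v')|\ge|z-z'|/2$ throughout.

Second, for $s\in[0,1]$ and $t\in[2,4]$, summing first in $n$ gives
$$\sum_z\omega_z(s,y)\omega_z(t,x)\lesssim\sum_v(1+|x-y-2(t-s)v|)^{-d-1}\lesssim1.\tag{5.3}$$

We quote the following result.

**Refined decoupling** [GIOW, Theorem 4.2]. *Let $\epsilon>0$ and $V\ge2$. Let $Z\subset\{z:|z|\le V\}$ and $\frac12\le|e_z|\le1$. Suppose each point of $\Sigma$ lies in at most $m$ of the tubes $\{|x-n-2tv|\le V^\epsilon\}$, $z\in Z$. Then*
$$\Big\|\sum_{z\in Z}e_z\phi_z\Big\|_{L^p(\Sigma)}^p\lesssim_\epsilon V^\epsilon\,m^{p/2-1}\,\#Z.\tag{5.4}$$

This is the cited theorem for the paraboloid in $\mathbb R^{d+1}$, at scale $R\sim V^2$; see also [GMO, Lemma 3.2]. To match the normalisations, multiply by a Schwartz function of $t$ with compact Fourier support, and change variables by $(t,x)\mapsto(V^2t,Vx)$. The $\phi_z$ become wave packets of comparable $L^p$ norms on tubes of radius $R^{1/2}$ and length $R$. The region $|x|\gg V$ is negligible by rapid decay.

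Our packets have unrestricted frequencies, so we replace the loss in $V$ by a loss in their number.

**Lemma 9.** *Let $1\le\#Z=L<\infty$ and $\frac12\le|e_z|\le1$. Suppose that $\sum_{z\in Z}\omega_z\le m$ on $\Sigma$. Then, for every $\epsilon>0$,*
$$\Big\|\sum_{z\in Z}e_z\phi_z\Big\|_{L^p(\Sigma)}^p\lesssim_\epsilon m^{p/2-1}L^{1+\epsilon}.$$

*Proof.* Note that $m\ge1$. Join $z,z'\in Z$ when $|z-z'|\le L^p$. Let $\Psi_i$ be the sums of $e_z\phi_z$ over the connected components.

Each component has diameter at most $V=2L^{p+1}$. A lattice translation and a Galilean boost move it into $\{|z|\le V\}$. They preserve the $L^p(\Sigma)$ norm and the bound $m$, and they change the coefficients only by unimodular factors. At most $CV^{(d+1)\epsilon}m$ of the tubes of radius $V^\epsilon$ contain a given point of $\Sigma$. Applying (5.4) and renaming $\epsilon$, we get
$$\sum_i\|\Psi_i\|_{L^p(\Sigma)}^p\lesssim_\epsilon m^{p/2-1}L^{1+\epsilon}.$$

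Put $H=\sum_i|\Psi_i|\lesssim L$. At each point, either $H\le2\max_i|\Psi_i|$, or $\sum_i|\Psi_i|^2\le H^2/2$. In the latter case $H^2\le2\sum_{i\ne i'}|\Psi_i||\Psi_{i'}|$. Therefore
$$H^p\lesssim\sum_i|\Psi_i|^p+L^{p-2}\sum_{\substack{z,z'\in Z\\|z-z'|>L^p}}\omega_z\omega_{z'}.$$
By (5.2), the last term has integral $O(L^{p-2}L^2L^{-p})=O(1)$ over $\Sigma$. ∎

**Lemma 10.** *If $1\le\#Z=L<\infty$ and $|e_z|\le1$, then*
$$\Big\|\sum_{z\in Z}e_z\phi_z\Big\|_{L^2([0,1];L^\infty)}\lesssim L^{1-\frac1{2(d-1)}}.$$

*Proof.* Partition velocity space into cubes $\tau$ of side $V\ge1$. Let $\Psi_\tau$ be the sum over the $L_\tau$ packets with $v\in\tau$. Separating pairs of equal or adjacent cubes from the other pairs gives
$$\Big|\sum_\tau\Psi_\tau\Big|^2\lesssim\sum_\tau|\Psi_\tau|^2+\sum_{\substack{z,z'\in Z\\|v-v'|\ge V}}\omega_z\omega_{z'}.$$
The spatial Fourier support of $\Psi_\tau$ lies in a cube of side $3V$. Bernstein's inequality and (5.1) give
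$$\|\Psi_\tau\|_{L^2_tL^\infty_x}^2\lesssim V^{d-2}\|\Psi_\tau(0)\|_2^2\le V^{d-2}L_\tau.$$
With (5.2), the square of the desired norm is $O(V^{d-2}L+L^2/V)$. Choose $V=L^{1/(d-1)}$. ∎

### 5.2. Proof of Proposition 8

Put $c_z=\iint F\,\overline{\phi_z}\,dy\,ds$. These are the frame coefficients of $\int e^{-is\Delta}F(s)\,ds$. Hence $TF(t)=\sum_zc_z\phi_z(t)$ in $L^2$ for $t\ge1$.

For dyadic $c>0$, let $Z_c=\{z:c/2<|c_z|\le c\}$ and $L_c=\#Z_c$. By (5.1),
$$cL_c^{1/2}\lesssim\|F\|_{L^2_tL^{2d/(d+2)}_x}.$$
Pairing $F$ with $\sum_{z\in Z_c}(c_z/|c_z|)\phi_z$ and using Lemma 10 gives
$$cL_c^{\frac1{2(d-1)}}\lesssim\|F\|_{L^2_tL^1_x}.$$
Taking a geometric mean, we obtain
$$cL_c^{1/b}\lesssim N(F),\qquad\frac1b=\frac{1-\lambda}2+\frac\lambda{2(d-1)}.\tag{5.5}$$
The condition $\lambda<\lambda_0$ says precisely that $b<b_0:=2(d+1)/d$. Fix $b_1\in(b,b_0)$.

By (5.3), $\sum_z|c_z|\omega_z\lesssim\|F\|_{L^1_tL^1_x}$ on $\Sigma$. Thus Lemma 9 applies to each nonempty $Z_c$, with $e_z=c_z/c$ and $m=C\|F\|_{L^1_tL^1_x}/c$. Note that $\frac12-\frac1p=\frac1{d+2}$ and $\frac1p=\frac{d+1}{d+2}\cdot\frac1{b_0}$. Choosing $\epsilon$ small, we get
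$$\Big\|\sum_{z\in Z_c}c_z\phi_z\Big\|_{L^p(\Sigma)}\lesssim\|F\|_{L^1_tL^1_x}^{\frac1{d+2}}\big(cL_c^{1/b_1}\big)^{\frac{d+1}{d+2}}.$$
By (5.5), $Z_c$ is empty unless $c\lesssim N(F)$, and
$$cL_c^{1/b_1}\lesssim N(F)\,\big(c/N(F)\big)^{1-b/b_1}.$$
Summing the geometric series in $c$ proves the proposition. ∎

## 6. Proof of Theorem 4

**Lemma 11.** *Assume (1.4). Let $1<u,w<\infty$ satisfy*
$$\frac1{u'}>\frac1r+\kappa,\qquad\frac1{w'}>d\kappa.\tag{6.1}$$
*Let $F$ be supported in $[0,1]\times\mathbb R^d$ and $G$ in $\Sigma$, with $|F|,|G|\le1$. Suppose that each $F(s)$ vanishes outside a set of measure $X$, and each $G(t)$ outside a set of measure $Y$. Then, for scalar functions $\alpha(s)$ and $\beta(t)$,*
$$|\langle T(\alpha F),\beta G\rangle|\lesssim X^{1/\tilde r'}Y^{1/r'}\|\alpha\|_{L^u[0,1]}\|\beta\|_{L^w[2,4]},$$
*where the pairing is over space and time.*

*Proof.* First suppose that $F$ and $G$ vanish outside sets of times of measures $A$ and $B$, respectively. Put
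$$\mathcal N=\frac{|\langle TF,G\rangle|}{AXBY},\qquad W=AYX^{(d-2)/d}.$$
The dispersive estimate and (5.1) give, respectively,
$$\mathcal N\lesssim1,\qquad\mathcal N^2\lesssim W^{-1}.\tag{6.2}$$
Proposition 8 and $\|G\|_{p'}\le(BY)^{1/p'}$ give
$$\mathcal N^{2(d+2)}\lesssim A^{-(d+1)}X^{-(d+1)(d-2)(1-\lambda)/d}(BY)^{-d}=W^{-d}A^{-1}B^{-d}X^{\eta/d},\tag{6.3}$$
where $\eta=(d-2)((d+1)\lambda-1)$.

As $\lambda\uparrow\lambda_0$, we have $\eta\uparrow1$. Choose $\lambda$ so that (1.4) and (6.1) remain true with $\kappa_1=\kappa/\eta$ in place of $\kappa$. Raise the three inequalities in (6.2) and (6.3) to the positive powers
$$2\delta-4\kappa_1,\qquad\frac1r-d\kappa_1,\qquad\kappa_1,$$
and multiply. The total power of $\mathcal N$ is $1$, so
$$\mathcal N\lesssim W^{-1/r}A^{-\kappa_1}B^{-d\kappa_1}X^{\kappa/d}.$$
By the definition of $\kappa$, this says that
$$|\langle TF,G\rangle|\lesssim A^{1-1/r-\kappa_1}B^{1-d\kappa_1}X^{1/\tilde r'}Y^{1/r'}.\tag{6.4}$$
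The exponents of $A$ and $B$ strictly exceed $1/u$ and $1/w$.

Now normalise $\|\alpha\|_u=\|\beta\|_w=1$. Split $[0,1]$ into $\{|\alpha|\le1\}$ and the sets $\{2^{h-1}<|\alpha|\le2^h\}$, $h\ge1$, which have measure $O(2^{-hu})$. Split $[2,4]$ likewise using $\beta$. Applying (6.4) to each pair of pieces gives two convergent geometric series. ∎

*Proof of Theorem 4.* By (1.3), the upper bound in (1.5) is equivalent to $1/\tilde q>1/r+\kappa$. In particular $1<q,\tilde q<\infty$. By (1.4), both $1/r+\kappa$ and $d\kappa$ are less than $1/2$. We may therefore choose $u,w$ satisfying (6.1) and
$$u<\min(2,\tilde q'),\qquad w<\min(2,q').\tag{6.5}$$

Let $F,G$ be finite linear combinations of indicators of boxes. Split their spatial supports according to the decreasing rearrangement, as in [KT, Lemma 5.1]. This gives
$$F(s)=\sum_k\alpha_k(s)F_k(s),\qquad G(t)=\sum_l\beta_l(t)G_l(t).$$
Here $F_k(s)$ is bounded by $2^{-kd/(2\tilde r')}$ and supported on a set of measure $O(2^{kd/2})$. Likewise, $G_l(t)$ is bounded by $2^{-ld/(2r')}$ and supported on a set of measure $O(2^{ld/2})$. The coefficients are nonnegative. Since $r',\tilde r'\le2$, they satisfy
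$$\|\alpha(s)\|_{\ell^2}\lesssim\|F(s)\|_{\tilde r'},\qquad\|\beta(t)\|_{\ell^2}\lesssim\|G(t)\|_{r'}.\tag{6.6}$$

Decompose $\{s<t\}$ into Whitney squares $I\times J$. Here $I$ and $J$ are non-adjacent dyadic intervals of the same length $2^j$, with adjacent parents. Thus $J$ is the translate of $I$ by $2|I|$ or $3|I|$.

Write $\langle h\rangle_{I,u}=(|I|^{-1}\int_Ih^u)^{1/u}$ and $\nu=1-1/q-1/\tilde q\in[0,1)$. We claim that, for some $\epsilon>0$,
$$|\langle T(1_I\alpha_kF_k),1_J\beta_lG_l\rangle|\lesssim2^{j(1+\nu)}\,2^{-\epsilon(|k-j|+|l-j|)}\langle\alpha_k\rangle_{I,u}\langle\beta_l\rangle_{J,w}.\tag{6.7}$$

Suppose first that $j=0$. Conditions (1.4) and (6.1) are open. Lemma 11 therefore applies, with the same $u,w$, to the four pairs given by $1/r_1=1/r\pm\epsilon_1$ and $1/\tilde r_1=1/\tilde r\pm\epsilon_1$, for small $\epsilon_1>0$. It produces the factor
$$2^{\frac{kd}2(\frac1{\tilde r}-\frac1{\tilde r_1})+\frac{ld}2(\frac1r-\frac1{r_1})}.$$
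Choosing the signs according to those of $k$ and $l$ proves (6.7).

For general $j$, rescale time by $2^j$ and space by $2^{j/2}$. This replaces $(k,l)$ by $(k-j,l-j)$. It multiplies the pairing by $2^{j(2-\frac d2(1-1/r-1/\tilde r))}=2^{j(1+\nu)}$. Hence (6.7) holds for all $j$.

If $\nu=0$, we use
$$2^j\langle\alpha_k\rangle_{I,u}\langle\beta_l\rangle_{J,w}\lesssim\int_IM_u\alpha_k\,M_w\beta_l.$$
Each $I$ occurs in at most two squares. Summing (6.7) and applying Cauchy–Schwarz gives
$$|\langle TF,G\rangle|\lesssim\sum_{j,k,l}2^{-\epsilon(|k-j|+|l-j|)}\int M_u\alpha_k\,M_w\beta_l\lesssim\int\|M_u\alpha\|_{\ell^2}\|M_w\beta\|_{\ell^2}.$$
Hölder's inequality, [FS], (6.5) and (6.6) bound this by $C\|F\|_{L^{\tilde q'}_tL^{\tilde r'}_x}\|G\|_{L^{q'}_tL^{r'}_x}$.

If $\nu>0$, put $f=\|\alpha\|_{\ell^2}$ and $g=\|\beta\|_{\ell^2}$. Summing (6.7) first in $k$ and $l$ gives
$$|\langle TF,G\rangle|\lesssim\sum_{I\times J}|I|^{1+\nu}\langle f\rangle_{I,u}\langle g\rangle_{J,w}\lesssim\iint\frac{M_uf(s)\,M_wg(t)}{|t-s|^{1-\nu}}\,ds\,dt.$$
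Since $1/\tilde q'+1/q'=1+\nu$, the Hardy–Littlewood–Sobolev inequality, (6.5) and (6.6) give the same bound. Duality completes the proof. ∎

## References

[BCL] N. Bez, J. Cunanan, S. Lee, *Inhomogeneous Strichartz estimates in some critical cases*, Proc. Amer. Math. Soc. 148 (2020), 639–652; arXiv:1902.01125.

[BL] J. Bergh, J. Löfström, *Interpolation Spaces: An Introduction*, Springer, 1976.

[C] M. Christ, *Weak type (1,1) bounds for rough operators*, Ann. of Math. 128 (1988), 19–42.

[Fe] C. Fefferman, *Inequalities for strongly singular convolution operators*, Acta Math. 124 (1970), 9–36.

[FS] C. Fefferman, E. M. Stein, *Some maximal inequalities*, Amer. J. Math. 93 (1971), 107–115.

[Fo] D. Foschi, *Inhomogeneous Strichartz estimates*, J. Hyperbolic Differ. Equ. 2 (2005), 1–24.

[GIOW] L. Guth, A. Iosevich, Y. Ou, H. Wang, *On Falconer's distance set problem in the plane*, Invent. Math. 219 (2020), 779–830.

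[GMO] L. Guth, D. Maldague, C. Oh, *Small cap decoupling for the paraboloid in $\mathbb R^n$*, arXiv:2307.06445.

[H] S. Hadama, *An alternative proof of the Keel–Tao endpoint Strichartz estimates*, arXiv:2610.40434.

[KT] M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998), 955–980.

[K] Y. Koh, *Improved inhomogeneous Strichartz estimates for the Schrödinger equation*, J. Math. Anal. Appl. 373 (2011), 147–160.

[KS] Y. Koh, I. Seo, *Inhomogeneous Strichartz estimates for Schrödinger's equation*, J. Math. Anal. Appl. 442 (2016), 715–725.

[LS1] S. Lee, I. Seo, *A note on unique continuation for the Schrödinger equation*, J. Math. Anal. Appl. 389 (2012), 461–468.

[LS2] S. Lee, I. Seo, *On inhomogeneous Strichartz estimates for the Schrödinger equation*, Rev. Mat. Iberoam. 30 (2014), 711–726.

[T] R. J. Taggart, *Inhomogeneous Strichartz estimates*, Forum Math. 22 (2010), 825–853.

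[V] M. C. Vilela, *Inhomogeneous Strichartz estimates for the Schrödinger equation*, Trans. Amer. Math. Soc. 359 (2007), 2123–2136.
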